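\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Warning}[Theorem]{Warning}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vb}{\overline{\mathcal{V}}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}
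\newcommand{\wri}{\operatorname{wr}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Vertex algebras of four-manifolds]{Vertex algebras of smooth four-manifolds via coloured link homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a vertex superalgebra to every smooth oriented four-manifold, using the deformation of $\gl_N$ link homology in which components are coloured by complex numbers. The colours become the coordinates of the fields, and link splitting becomes the operator product. For generic equivariant parameters the result is a lattice vertex algebra built from the intersection form. Modulo torsion, the family contains Nakajima's level $N$ affine algebras, obeys the blow-up formula predicted by Feigin and Gukov, and distinguishes a pair of homeomorphic four-manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

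\subsection{Coloured link homology}
Batson and Seed \cite{BS} deformed Khovanov homology by attaching a complex number, called a colour, to each component of a link. Cautis and Kamnitzer \cite{CK} extended the deformation to $\mathfrak{sl}_m$ and explained its origin: the colours are the positions of points on a curve, and the deformation comes from the Beilinson--Drinfeld Grassmannian. A link with $r$ components thus determines a complex of sheaves on $\C^r$, which breaks into a tensor product where the colours are distinct. Gorsky and Hogancamp \cite{GH} put deformations of this kind in an algebraic form (see \cite{BGHW,S} for $\gl_N$ and $\gl_2$), and that is the form used here.

Sheaves on the powers of a curve which factor away from the diagonals are the raw material of vertex algebras \cite{BD}. To obtain an algebra one must also be able to put two objects together. Two links can be linked in many ways, but two surfaces in a four-manifold can simply be superimposed. This suggests that coloured link homology should attach vertex algebras to four-manifolds.

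\subsection{Vertex algebras and four-manifolds}
Such an invariant is predicted by physics. Gadde, Gukov and Putrov \cite{GGP} and Feigin and Gukov \cite{FG} proposed that a smooth four-manifold $X$ and a gauge group determine a vertex algebra $\mathrm{VOA}[X]$. For $U(1)$ it should be essentially the lattice vertex algebra of $H_2(X;\Z)$. For an ALE space it should account for the affine Lie algebra found by Nakajima \cite{N}. Blowing up a point should tensor it with the Urod algebra of \cite{BFL}. The vertex algebra underlying the Urod algebra is affine $\mathfrak{sl}_2$ at level one, whose counterpart for $U(N)$ consists of $N$ complex free fermions.

The proposal rests on a six-dimensional field theory. There are mathematical constructions in the toric case (see \cite{FG,Bu}), but we know of no earlier one which applies to all smooth four-manifolds and is sensitive to the smooth structure.

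\subsection{Vertex algebras from coloured links}
We give such a construction. It depends on a monic polynomial $P$ of degree $N$, whose coefficients are the usual equivariant parameters of $\gl_N$ homology. The results are these.
\begin{enumerate}
\item Coloured $\gl_N$ homology is functorial for cobordisms in $S^3\times[0,1]$, and link splitting is a natural isomorphism (Theorem \ref{thm:functor}).
\item Every smooth oriented four-manifold $X$ has a vertex superalgebra $\V(X)$, and embeddings induce homomorphisms (Theorem \ref{thm:main}).
\item When $P$ has distinct roots, $\V(X)$ is the lattice vertex algebra of $N$ copies of $H_2(X;\Z)$, with the negative of the intersection form (Theorem \ref{thm:free}).
\item Let $\Vb(X)$ be the quotient of $\V(X)$ by its torsion over the ring of parameters. An ADE configuration of $(-2)$-spheres generates the corresponding affine vertex algebra of level $N$ inside $\Vb(X)$, and a $(-1)$-sphere generates the algebra $\sF$ of $N$ complex free fermions (Corollary \ref{cor:spheres}).
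\item Over a generic line of parameters, $\Vb$ takes connected sums to tensor products and $\Vb(X\#\CPb)\cong\Vb(X)\otimes\sF$ (Theorem \ref{thm:blowup}).
\item For every $N\ge2$, the graded vertex algebra $\Vb(X)$ distinguishes two homeomorphic compact four-manifolds with boundary (Theorem \ref{thm:exotic}).
\end{enumerate}
So the general member of the family knows only the intersection form. The smooth structure appears in the way the family degenerates when roots of $P$ collide.

We do not claim that $\V(X)$ is all of the physical $\mathrm{VOA}[X]$. We construct no conformal vector. The centre of mass fields of \cite{FG} are absent, since $\Vb(S^4)$ is the ground ring, and $\Vb(\mathbb{CP}^2)$ has no fibre where $P$ has a multiple root (Corollary \ref{cor:adjunction}). Nor do we determine the torsion of $\V(X)$.

\subsection{Splitting links and multiplying surfaces}
The space $\V(X)$ is modelled on the skein lasagna module of Morrison, Walker and Wedrich \cite{MWW1}, which is spanned by surfaces in $X$ ending on links labelled by homology classes. We give each component of the surface a colour, and we take homology with coefficients in distributions in these colours. To multiply two surfaces, we superimpose them, add $z$ to the colours of the first, and apply the inverse of link splitting. Its poles at $z=0$ are the poles of the operator product expansion.

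Several steps adapt earlier work. The proof of functoriality follows the strategy of Bar-Natan \cite{BN}, Blanchet \cite{Bl} and Ehrig--Tubbenhauer--Wedrich \cite{ETW}. Gujral and Levine \cite{GL} used the Batson--Seed complex to show that Khovanov maps between split links ignore the linking of cobordisms. Balls placed at double points of surfaces appear in \cite{MWW2}, and the uncoloured analogue of (3) is proved there and, for $N=2$, by Ren and Willis \cite{RWi}. The manifolds in (6) are Akbulut's \cite{A}. Ren and Willis distinguished them with the Khovanov lasagna module, and the degree estimate in the appendix follows their approach.

\section{Algebraic background}\label{sec:background}

\subsection{Notation}
Manifolds are smooth and oriented, and four-manifolds are connected. Links and surfaces are unframed. Tensor products of complexes obey the Koszul sign rule.

Fix $N\ge1$, a commutative $\C$-algebra $\kk$ and a monic $P\in\kk[x]$ of degree $N$. Then $A=\kk[x]/(P)$ is a Frobenius algebra. Its trace $\tr$ takes the coefficient of $x^{N-1}$, and its copairing is
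$$\delta(x_1,x_2)=\frac{P(x_1)-P(x_2)}{x_1-x_2}.$$
If $\kk$ is a domain and $P$ has nonzero discriminant, $\KK$ denotes a field containing $\kk$, the roots $r_1,\dots,r_N$ of $P$, and elements $\theta_i$ with $\theta_i^2=P'(r_i)$. Then $\tr(a)=\sum_i a(r_i)\theta_i^{-2}$.

The \emph{universal} case is $\kk=\C[r_1,\dots,r_N]^{S_N}$ with $P=\prod(x-r_i)$. It has a $q$-grading in which $x$ and the $r_i$ have degree $2$. Complexes and chain maps are constructed in the universal case and carried to the others by base change.

\begin{Warning}
Colours are never representations: every strand carries the standard representation. We also need to label strands by roots of $P$, and these labels are called \emph{pigments}.
\end{Warning}

\subsection{Foams}
We use the $\gl_N$ foams of Robert and Wagner \cite{RWa}, in the form of \cite[Sections 2 and 3]{ETW}. We need the following facts.

\begin{enumerate}
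\item[(F1)] Closed webs have finitely generated free state spaces, multiplicative under disjoint union. The state space of a circle is $A$, with $1$ in $q$-degree $1-N$. Dotted surfaces are evaluated using the Frobenius algebra $A$.
\item[(F2)] A crossing drawn pointing upward has two resolutions, the oriented resolution $I$ and the web $U$ with a thick edge. Write $x_1,x_2$ for the dots at the lower left and right, and $x_1',x_2'$ for those at the upper left and right. There are foams $\zeta:I\to U$ and $\eta:U\to I$ such that $\zeta\eta$ and $\eta\zeta$ both equal $x_1-x_2'$. On both resolutions $x_1+x_2=x_1'+x_2'$, and on $U$ we have $\delta(x_1,x_2)=0$.
\item[(F3)] Assign $U\{N\}\xrightarrow{\eta}I\{N-1\}$ to a positive crossing and $I\{1-N\}\xrightarrow{\zeta}U\{-N\}$ to a negative one. Here $\{\cdot\}$ raises the $q$-degree and $I$ has homological degree $h=0$. The resulting complex $C(T)$ of a tangle diagram is invariant under Reidemeister moves, up to equivalences of bidegree $(h,q)=(0,0)$. If $T$ and $T'$ have the same $2n$ endpoints and $\bar T$ is the reflection of $T$, then $\Hom(C(T),C(T'))\cong C(\bar T\cup T')\{n(N-1)\}$.
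\item[(F4)] Over $\KK$, say that a thin edge has pigment $i$ on the summand where its dot equals $r_i$. Choose pigments for all thin edges of a resolved link diagram. The corresponding summand of the state space is one-dimensional if, at each $U$, the two incoming pigments are distinct and form the same set as the outgoing ones. Otherwise it is zero \cite{G,RWe}.
\end{enumerate}

\subsection{The coloured complexes}
Let $\sO$ be a polynomial ring over $\C$ whose variables have bidegree $(2,-2)$. A \emph{colouring} assigns a variable to each component of a tangle or surface. At a crossing, let $w_1$ and $w_2$ be the colours entering on the left and right, and put $u=w_1-w_2$. Following \cite{GH}, replace the differential of the crossing by
$$d^+=\eta+u\zeta \quad\text{(positive crossing)},\qquad d^-=\zeta+u\eta\quad\text{(negative crossing)}.$$
By (F2), both square to $w_1(x_1-x_2')+w_2(x_2-x_1')$. We obtain a differential $d$ on $\Psi(T):=C(T)\otimes\sO$ with
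$$d^2=\sum_{p\text{ incoming}}w_px_p-\sum_{p\text{ outgoing}}w_px_p,$$
where $p$ runs over the endpoints. Thus $\Psi(L)$ is a complex when $L$ is a link. So is $\Hom(\Psi(T),\Psi(T'))$ when $T$ and $T'$ have the same coloured boundary. These complexes involve only differences of colours.

\begin{Lemma}\label{lem:rigid}
Suppose that $T,T'$ have the same $2n$ coloured endpoints and that $\bar T\cup T'$ is an unlink with $k$ components. Let $M=H^0\Hom(\Psi(T),\Psi(T'))$. Setting the colours to zero identifies $M$ with $H^0\Hom(C(T),C(T'))$, and the homology of $\Hom(\Psi(T),\Psi(T'))$ is $\sO\otimes M$. The part of $M$ in $q$-degree $(N-1)(n-k)$ is one-dimensional.
\end{Lemma}
\begin{proof}
By (F3), the homology of $\Hom(C(T),C(T'))$ is $A^{\otimes k}$. It lies in degree $h=0$ and is generated in the stated $q$-degree. Filter the coloured complex by polynomial degree in the colours. The filtration is finite in each homological degree. The first page is $\sO\otimes A^{\otimes k}$, which lies in even degrees, so the spectral sequence degenerates.
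\end{proof}

\subsection{Pigments}\label{sec:pigments}
Extend scalars to $\KK$. The dots on the edges of a diagram commute with $d$, so $\Psi(T)$ splits according to the pigments of the edges. At a crossing, $x_1-x_2'=x_1'-x_2$ is null-homotopic, with homotopy $\zeta$ or $\eta$. Hence a summand is contractible if the pigment changes along some strand, and
$$\Psi(T)\otimes\KK\simeq\bigoplus_\pi\Psi(T)_\pi ,$$
where $\pi$ assigns a pigment to each component. The summand $\Psi(T)_\pi$ is a single pigmented web with zero differential. Its resolution is $I$ where equal pigments cross and $U$ where different pigments cross. For a link it is free of rank one over $\KK\otimes\sO$ by (F4), and it lies in even homological degrees.

For a cobordism $F$ between tangles with $2n$ endpoints put $\chi'(F)=\chi(F)-n$. Suppose that the tangles are crossingless and that $F$ is a surface in $D^2\times[0,1]$ with constant pigment $i$. A handle of this pigment evaluates to $\theta_i^2$ and a sphere to $\theta_i^{-2}$. So $\theta_i^{\chi'(F)}F$ does not depend on $F$. We call it the \emph{standard isomorphism}. Standard isomorphisms are preserved by composition and by planar gluing.

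For constant $\pi=i$, the web $\Psi(T)_i$ is the oriented resolution. The component $\Psi(T)_i\to\Psi(T')_i$ of a chain map $f$ is therefore a multiple of the standard isomorphism. We denote the multiple by $\mu_i(f)$. It depends only on the homotopy class of $f$.

\subsection{Lattice vertex algebras and free fermions}
See \cite{K,FBZ} for background. Let $\Gamma$ be an abelian group with a symmetric integral form $(\ ,\ )$. Let $V_\Gamma$ be the commutative algebra generated by the coefficients of power series $E^\gamma(w)$, for $\gamma\in\Gamma$, subject to
\begin{equation}\label{eq:arcs}
E^\gamma(w)E^{\gamma'}(w)=E^{\gamma+\gamma'}(w),\qquad E^0(w)=1.
\end{equation}
Taking logarithms identifies it with $\C[\Gamma]\otimes\operatorname{Sym}(\Gamma\otimes t^{-1}\C[t^{-1}])$. Put $e^\gamma=E^\gamma(0)$. The coefficient of $w^k$ in $E^\gamma(w)$ has weight $\frac12(\gamma,\gamma)+k$. The vertex superalgebra structure is
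\begin{multline}\label{eq:lattice}
Y\Big(\prod_aE^{\gamma_a}(w_a),z\Big)\prod_bE^{\gamma_b'}(w_b')\\
=\varepsilon\Big(\sum\gamma_a,\sum\gamma_b'\Big)\prod_{a,b}(z+w_a-w_b')^{(\gamma_a,\gamma_b')}\prod_aE^{\gamma_a}(z+w_a)\prod_bE^{\gamma_b'}(w_b').
\end{multline}
Here the \emph{cocycle} $\varepsilon$ is any bimultiplicative sign with
$$\varepsilon(\gamma,\gamma')\varepsilon(\gamma',\gamma)=(-1)^{(\gamma,\gamma')+(\gamma,\gamma)(\gamma',\gamma')}.$$
Two choices differ by a coboundary with values in $\C^\times$, so they give isomorphic algebras.

Let $\sF$ be the vertex superalgebra over $\kk$ freely generated by odd fields $\psi^\pm(a)$ of weight $\frac12$, linear in $a\in A$, whose only singular product is
$$\psi^+(a)(z)\,\psi^-(b)(w)\sim\frac{\tr(ab)}{z-w}.$$
Dual bases of $A$ identify $\sF$ with $N$ complex free fermions. The modes form a Clifford algebra, and every $\sF$-module is the tensor product of $\sF$ with the space of vectors killed by all annihilation operators.

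\section{Maps from cobordisms}\label{sec:functor}

A \emph{lasagna diagram} consists of a $4$-ball $B'$, disjoint $4$-balls $B_1,\dots,B_k$ in its interior, and a compact surface $S$ properly embedded in the region between them. The surface meets the boundary spheres in links $L'$ and $L_1,\dots,L_k$. A \emph{partition} of a link or surface divides its components into parts, which may be empty. Given a partition in which different parts have no colour in common, $\sO'$ denotes the ring obtained from $\sO$ by inverting the differences between colours of different parts.

\begin{Theorem}\label{thm:functor}
\begin{enumerate}
\item A coloured link $L$ in the boundary of a $4$-ball determines $\Psi(L)$ up to canonical homotopy equivalence. A coloured lasagna diagram determines a homotopy class of maps $\Psi(S):\bigotimes_j\Psi(L_j)\to\Psi(L')$ of degree $h=0$. These maps are isotopy invariant, are compatible with diffeomorphisms, gluing and substitution of colours, and can be written using only differences of colours.
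\item A partition $L=L^1\cup\dots\cup L^n$ determines a homotopy equivalence
$$\Phi:\Psi(L)\to\Psi(L^1)\otimes\dots\otimes\Psi(L^n)$$
over $\sO'$, of degree $h=0$. Up to homotopy, $\Phi$ commutes with dots, carries $\Psi(S)$ to $\bigotimes_a\Psi(S^a)$ for every partitioned lasagna diagram, and is compatible with permuting and subdividing the parts. It is the identity if only one part is nonempty.
\end{enumerate}
\end{Theorem}

The proof occupies the rest of this section.

\subsection{Reidemeister moves}
Let $T,T'$ be the two sides of a Reidemeister move. By Lemma \ref{lem:rigid}, the equivalence in (F3) and its inverse lift uniquely to the coloured complexes, and the lifts are again inverse to each other. The lemma holds equally over the subring generated by differences of colours, so the lifts can be chosen there.

\begin{Lemma}\label{lem:normal}
The lift $f$ can be rescaled by a complex number so that $\mu_i(f)=\theta_i^{\wri(T)-\wri(T')}$ for all $i$, where $\wri$ is the writhe.
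\end{Lemma}
\begin{proof}
The component of $f$ between the oriented resolutions is a combination of dotted discs. So $\mu_i(f)=a(r_i)\theta_i^m$ for some $a\in A$ and $m\in\Z$ independent of $i$. The same holds for $f^{-1}$, and therefore $a$ divides a power of $P'$. Now $A$ is the polynomial ring in $x$ and the first $N-1$ elementary symmetric functions of the $r_i$. If $N=1$ then $P'=1$ and $a$ is a constant. If $N\ge2$ then $P'$ is monic of degree one in the last variable, up to sign, and hence irreducible. So $\mu_i(f)=c\,\theta_i^{m'}$ with $c\in\C^\times$. The oriented resolution of $T$ is shifted by $(N-1)\wri(T)$, while $\theta_i$ has $q$-degree $N-1$ and standard isomorphisms have $q$-degree $0$. This gives $m'=\wri(T)-\wri(T')$.
\end{proof}

Assign these normalized maps to Reidemeister moves, and the usual surfaces to births, deaths and saddles. A movie $S$ from $T$ to $T'$ then gives a map $\Psi(S)$ of bidegree $(0,(1-N)\chi'(S))$. Each elementary map commutes with dots up to homotopy. Hence over $\KK$ we have $\Psi(S)=\sum_\pi\Psi(S)_\pi$, summed over pigmentations of the components of $S$. The term with constant pigment $i$ is the standard isomorphism multiplied by
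\begin{equation}\label{eq:mu}
\theta_i^{-\chi'(S)+\wri(T)-\wri(T')} .
\end{equation}

\subsection{Movie moves}
Isotopic cobordisms in $\R^3\times[0,1]$ are related by the movie moves of Carter and Saito \cite{CS} (see also \cite[Section 8]{BN}). Distant events commute because all our maps are even. In each remaining move the surface is a union of $k$ discs, whose boundary $\bar T\cup T'$ is an unlink. Both sides of the move therefore lie in the one-dimensional space of Lemma \ref{lem:rigid}. By \eqref{eq:mu} they have the same nonzero value of $\mu_1$, so they are equal.

\subsection{Crossing changes}
If $u$ is invertible, then
$$\phi=\mathrm{id}_I\oplus u^{-1}\mathrm{id}_U$$
satisfies $\phi\,d^+=d^-\phi$. It is an isomorphism from the positive crossing to the negative one, of bidegree $(0,2-2N)$. Call a crossing of a partitioned diagram \emph{mixed} if its strands lie in different parts. Two diagrams which differ only at mixed crossings then have canonically isomorphic complexes over $\sO'$. We write $\phi$ for all these isomorphisms.

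\begin{Lemma}\label{lem:change}
If two partitioned movies differ only in the signs of mixed crossings, then $\phi$ intertwines their maps up to homotopy.
\end{Lemma}
\begin{proof}
This is clear for births, deaths and saddles, and for crossings which take no part in a move. So let $f$ and $\tilde f$ be the local maps of two versions of a Reidemeister move II or III. These moves preserve the writhe, so $\phi^{-1}\tilde f\phi$ has bidegree $(0,0)$. By Lemma \ref{lem:rigid} it is homotopic to $cf$ for some $c\in\sO'$. Since $\phi$ is the identity on oriented resolutions and $\mu_1(f)=\mu_1(\tilde f)=1$, we get $c=1$.
\end{proof}

\subsection{The sweep-around move}
Let $T$ be a coloured tangle with two ends, joined by an arc on its left. The arc can be carried to the right of $T$ by passing it either above or below $T$.

\begin{Lemma}\label{lem:sweep}
These two isotopies induce homotopic maps.
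\end{Lemma}
\begin{proof}
Let $T_1^\pm$ be a crossing of sign $\pm$ with $T$ inserted in its lower left edge. Let $T_2^\pm$ be the same crossing with $T$ inserted in its upper right edge. Sliding the other strand across $T$ gives a map $\beta^\pm:\Psi(T_1^\pm)\to\Psi(T_2^\pm)$. If we join the two left ends and the two right ends, then $T_1^\pm$ and $T_2^\pm$ become the left and right closures of $T$, each with a curl. The two isotopies create a curl, apply $\beta^+$ or $\beta^-$, and remove a curl.

Before the ends are joined, the other strand may be given a new colour $w_0$. Resolving the distinguished crossing gives $\Psi(T_j^\pm)=I_j\oplus U_j$ as graded objects. By (F2), the dots at the two ends of $T$ agree. So $I_j$ is a complex under the differential of $T$, and $\delta=\delta(x_1,x_2)$ annihilates $U_j$, where $x_1,x_2$ are the dots at the lower endpoints. The operator $\delta$ commutes with all foams. Writing $f_I:I_1\to I_2$ for a component of $f$, it follows that $f\mapsto\delta f_I$ is a chain map
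$$\Hom(\Psi(T_1^\pm),\Psi(T_2^\pm))\to\Hom(I_1,I_2).$$

The map $\phi$ is the identity on $I_j$. By Lemma \ref{lem:change}, the class of $\delta\beta^+_I-\delta\beta^-_I$ therefore vanishes once we invert $w_0-w$ for all colours $w$ of $T$. But the differential of $\Hom(I_1,I_2)$ does not involve $w_0$, so polynomials monic in $w_0$ act injectively on its homology. Hence $\delta\beta^+_I\simeq\delta\beta^-_I$ with nothing inverted. Now set $w_0$ equal to the colour of the open strand of $T$, and join the ends.

The oriented resolution of a curl contains a circle. Let $\iota$ and $\tr$ be its birth and death. A positive curl is created by $\iota$ and removed by $\tr\circ\,\delta$. A negative curl is created by $\delta\circ\iota$ and removed by $\tr$. Indeed, these are chain maps of the correct degree with the values of $\mu_i$ required by Lemma \ref{lem:normal}. So the two isotopies induce $\tr\circ\,\delta\beta_I^+\circ\iota$ and $\tr\circ\,\beta_I^-\delta\circ\iota$, which are homotopic.
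\end{proof}

Our functor is monoidal under disjoint union. A full rotation of the plane acts trivially, since it does so on state spaces. Morrison, Walker and Wedrich show that a functorial link homology in $\R^3$ with these two properties and the sweep-around property extends to links in abstract $3$-spheres and to lasagna diagrams (\cite[Sections 4 and 5]{MWW1}, \cite[Theorem 2.1]{MWW2}). Their argument is purely topological. Removing arcs from a lasagna diagram turns it into a cobordism in $\R^3\times[0,1]$ starting at the disjoint union of the $L_j$, and different choices are related by isotopies, rotations and sweep-around moves. It applies unchanged to unframed coloured links and homotopy classes of maps. This proves part (1) of Theorem \ref{thm:functor}.

\subsection{Link splitting}
Given a partitioned diagram, use $\phi$ to change the mixed crossings so that the parts lie in horizontal layers. Then translate the layers horizontally until their diagrams are disjoint. Define $\Phi$ to be the composite map. It does not depend on the translation, by isotopy invariance, or on the order of the layers, by Lemma \ref{lem:change}. Compatibility with dots and with permuting and subdividing parts follows.

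Given a partitioned movie, put every frame into layers in the same order. Each Reidemeister move remains a Reidemeister move, and by Lemma \ref{lem:change} the old and new movies are intertwined by $\phi$. The parts of the new cobordism lie in separate layers, so translating them is an isotopy to their disjoint union. Thus $\Phi$ is natural for cobordisms in $\R^3\times[0,1]$. It is compatible with disjoint unions, and hence natural for lasagna diagrams. This proves part (2).

\section{Vertex algebras from four-manifolds}\label{sec:vertex}

\subsection{Fillings}
Let $X$ be a four-manifold, possibly noncompact or with boundary. A \emph{skein} $\Sigma$ consists of finitely many disjoint $4$-balls in the interior of $X$ and a compact surface outside them, whose boundary is a link on the boundary of each ball. We orient these links as boundaries of surfaces inside the balls which close up $\Sigma$. Each component $C$ of the surface has a class $[C]\in H_2(X;\Z)$. For distinct components, the intersection number $C\cdot C'$ is the sum over the balls of the linking numbers of their boundaries.

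Give each component its own colour $w_C$ and let $\sO_\Sigma=\C[w_C]_C$. Let $\sD_\Sigma$ be the module of distributions supported at the origin, that is, of functionals on $\sO_\Sigma$ which vanish in all large degrees. Distributions of order $k$ have degree $h=-2k$. Put
$$F(\Sigma)=\Psi(\partial\Sigma)\otimes_{\sO_\Sigma}\sD_\Sigma ,$$
where $\Psi(\partial\Sigma)$ is the tensor product over $\kk\otimes\sO_\Sigma$ of the complexes of the boundary links. A \emph{filling} is a skein together with a class in $H(F(\Sigma))$, called its label.

Suppose we choose a new system of balls, with boundary transverse to $\Sigma$, such that every old ball is equal to a new one or lies in the interior of one. This cuts $\Sigma$ into a union $S$ of lasagna diagrams and a new skein $\Sigma'$. The inclusion $\Sigma'\subset\Sigma$ gives a ring map $\sO_{\Sigma'}\to\sO_\Sigma$, and dually a map $\sD_\Sigma\to\sD_{\Sigma'}$. Together with $\Psi(S)$ it defines a map $F(\Sigma)\to F(\Sigma')$, which we call \emph{enlargement}. We define
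$$\V(X)=\Big(\bigoplus_\Sigma H(F(\Sigma))\Big)\Big/(\text{ambient isotopy, enlargement}).$$
This $\kk$-module is graded by the class $\alpha=[\Sigma]$ and by $h$. We define the \emph{weight} to be
$$\Delta=-\tfrac12(h+\alpha^2),$$
where $\alpha^2=\alpha\cdot\alpha$, and the parity to be $2\Delta$ modulo $2$.

A dot $a\in A$ on a surface means a small ball containing an unknot labelled by $a$. Dots slide freely along components.

\begin{Remark}
If only distributions of order zero are allowed, this is the definition of the skein lasagna module \cite{MWW1,MWW2}, up to conventions about framings and signs. The higher distributions supply the derivatives of the fields.
\end{Remark}

\subsection{The product}
Call skeins $\Sigma_1,\dots,\Sigma_n$ \emph{compatible} if they have the same balls and disjoint surfaces. Their union $\Sigma$ is a partitioned skein. Put
$$\Theta(w)=\prod_{a<b}\ \prod_{C\subset\Sigma_a,\,C'\subset\Sigma_b}(w_C-w_{C'})^{-C\cdot C'}\cdot\Phi^{-1}\ :\ \bigotimes_a\Psi(\partial\Sigma_a)\to\Psi(\partial\Sigma).$$
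Introduce variables $z_1,\dots,z_n$ of degree $h=2$, and write $w+z$ for the substitution $w_C\mapsto w_C+z_a$, where $C\subset\Sigma_a$. Let $\T_a$ be the operator on $\sD_\Sigma=\bigotimes_a\sD_{\Sigma_a}$ dual to $\sum_{C\subset\Sigma_a}\partial/\partial w_C$, and put $e^{z\T}=\exp(\sum_az_a\T_a)$. For every polynomial $f$,
\begin{equation}\label{eq:shift}
f(w)\,e^{z\T}=e^{z\T}f(w+z).
\end{equation}
The colours act locally nilpotently on distributions. So $\Theta(w+z)$ can be expanded in powers of $w$, and we obtain a map
$$m(z_1,\dots,z_n)=e^{z\T}\circ\Theta(w+z):\ \bigotimes_aF(\Sigma_a)\to F(\Sigma)[[z_1,\dots,z_n]][(z_a-z_b)^{-1}].$$
The differential of $\Psi(\partial\Sigma_a)$ is unchanged when $z_a$ is added to all its colours. Together with \eqref{eq:shift}, this shows that $m$ is a chain map.

Let $\Lambda$ be $H_2(X;\Z)$ with the form $(\alpha,\beta)=-\alpha\cdot\beta$, and choose a cocycle $\varepsilon_0$ for $\Lambda$. For compatible homogeneous fillings $a,b$ of classes $\alpha,\beta$, define
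\begin{equation}\label{eq:Y}
Y(a,z)b=\varepsilon_0(\alpha,\beta)\,(-1)^{h(a)\beta^2}\,m(z,0)(a\otimes b)\ \in\ \V(X)((z)).
\end{equation}

\begin{Theorem}\label{thm:main}
Formula \eqref{eq:Y} makes $\V(X)$ a vertex superalgebra over $\kk$, graded by $H_2(X;\Z)$ and by weight, whose vacuum is the empty filling. Its isomorphism class does not depend on $\varepsilon_0$. An orientation-preserving embedding $X\to X'$ induces a homomorphism $\V(X)\to\V(X')$, where the cocycle of $X$ is pulled back from $X'$.
\end{Theorem}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Compatible fillings}

\begin{Lemma}\label{lem:m}
On homology, $m$ has the following properties.
\begin{enumerate}
\item It commutes with enlarging the common balls of the fillings.
\item Interchanging two adjacent fillings $a,b$ of classes $\alpha,\beta$, together with their variables, multiplies it by $(-1)^{h(a)h(b)+\alpha\cdot\beta}$.
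\item Let $f(z_1,z_2)=m(z_1,z_2,0)(a\otimes b\otimes c)$. Then $m(z_1,0)\big(a\otimes m(z_2,0)(b\otimes c)\big)$ is the expansion of $f(z_1,z_2)$ in the region $|z_1|>|z_2|$, and $m(z_2,0)\big(m(z_0,0)(a\otimes b)\otimes c\big)$ is the expansion of $f(z_0+z_2,z_2)$ in the region $|z_2|>|z_0|$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) The class of a component is the sum of the classes of the components into which an enlargement cuts it. So the scalar factor of $\Theta$ is preserved by $\sO_{\Sigma'}\to\sO_\Sigma$. The map $\sD_\Sigma\to\sD_{\Sigma'}$ commutes with each $\T_a$. The claim now follows from \eqref{eq:shift}, the naturality of $\Phi$, and the fact that the lasagna map of each part involves only differences of its colours.

(2) The first sign is the Koszul sign from Theorem \ref{thm:functor}(2). The second comes from the scalar factor of $\Theta$.

(3) Compatibility of $\Phi$ with subdivision gives
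$$\Theta_{1,2,3}\simeq\Theta_{1,23}\circ(1\otimes\Theta_{2,3})\simeq\Theta_{12,3}\circ(\Theta_{1,2}\otimes1),$$
where the subscripts record the partition. The first iterated product is
$$e^{z_1\T_1}\,\Theta_{1,23}(w+(z_1,0,0))\,e^{z_2\T_2}\,\Theta_{2,3}(w+(z_2,0)).$$
By \eqref{eq:shift}, moving $e^{z_2\T_2}$ to the left replaces $\Theta_{1,23}(w+(z_1,0,0))$ by the Taylor expansion in $z_2$ of $\Theta_{1,23}(w+(z_1,z_2,0))$. This is the first claim. For the second, move $e^{z_0\T_1}$ past $\Theta_{12,3}(w+(z_2,z_2,0))$ in the same way, and use $\Theta_{1,2}(w+(z_0,0))=\Theta_{1,2}(w+(z_0+z_2,z_2))$.
\end{proof}

\subsection{General position}

\begin{Lemma}\label{lem:position}
Any $n$ fillings are equivalent to compatible ones, and $m$ descends to a linear map
$$\V(X)^{\otimes n}\to\V(X)[[z_1,\dots,z_n]][(z_a-z_b)^{-1}].$$
\end{Lemma}
\begin{proof}
Call $n$ fillings \emph{separated} if the balls of each miss the other skeins and any two of the surfaces meet in finitely many points. This can be arranged by isotoping the fillings one at a time. Now enlarge each filling by the balls of the others and by small balls around the intersection points. Each added ball meets the surface of that filling in a standard disc or not at all, so its label is canonical. The fillings have become compatible. Thus $m$ is defined for separated fillings, and by Lemma \ref{lem:m}(1) it does not depend on the size of the small balls.

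Suppose that an isotopy of one filling takes one separated tuple to another. By Lemma \ref{lem:m}(1) we may shrink all the balls towards their centres, extending the surfaces by cones. A point and a surface moving in a generic one-parameter family in a four-manifold do not meet, and two surfaces in such a family meet in finitely many points at each time. So after perturbing the isotopy and taking the balls small enough, the tuple is separated at all times. Near any given time we can use fixed balls around the intersection points. Outside these balls the surfaces stay disjoint, so the resulting compatible tuples are carried to one another by a single ambient isotopy. Hence $m$ is locally constant in time, and therefore constant.

Suppose next that one filling is enlarged. By the previous paragraph we may first move its larger balls off the other skeins, and then Lemma \ref{lem:m}(1) applies. So $m$, computed on separated fillings, descends to $\V(X)^{\otimes n}$.

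Finally, take any compatible tuple. Choose $n$ disjoint small balls inside each common ball. Join the link of the $a$th filling to the $a$th small ball by a product cylinder, with the cylinders in general position. The cylinders induce equivalences, so we obtain a separated tuple which enlarges to the given one. By Lemma \ref{lem:m}(1), the two tuples have the same value of $m$.
\end{proof}

\subsection{The axioms}
By Lemma \ref{lem:position}, $Y$ is well defined. If $\mathbf 1$ is the empty filling, then $Y(\mathbf 1,z)b=b$ and $Y(a,z)\mathbf 1=e^{z\T}a=a+O(z)$.

The sign in \eqref{eq:Y} is bimultiplicative. It turns the sign of Lemma \ref{lem:m}(2) into $(-1)^{(h(a)+\alpha^2)(h(b)+\beta^2)}$, which is the sign $(-1)^{|a||b|}$ given by the parities. By Lemma \ref{lem:m}(3), the three series
$$Y(a,z_1)Y(b,z_2)c,\qquad(-1)^{|a||b|}Y(b,z_2)Y(a,z_1)c,\qquad Y(Y(a,z_1-z_2)b,z_2)c$$
are then expansions of a single element of $\V(X)[[z_1,z_2]][z_1^{-1},z_2^{-1},(z_1-z_2)^{-1}]$. This implies the Jacobi identity \cite[Sections 3.2 and 3.3]{FBZ}, so $\V(X)$ is a vertex superalgebra.

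Write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. The map $m(z,0)$ has degree $h=-2\,\alpha\cdot\beta$, and so $a_{(n)}b$ has weight $\Delta(a)+\Delta(b)-n-1$. Changing $\varepsilon_0$ by a coboundary rescales the graded pieces. An embedding carries fillings to fillings and commutes with $m$. This completes the proof.

\section{Free fields}\label{sec:free}

From now on $\kk$ is a domain and $P$ has nonzero discriminant. Let $\Vb(X)$ be the quotient of $\V(X)$ by the ideal of $\kk$-torsion elements. Since $\KK$ is flat over $\kk$, the algebra $\V(X)\otimes\KK$ is the one defined with coefficients in $\KK$, and $\Vb(X)$ embeds in it.

Write $\alpha_{(i)}$ for the class $\alpha$ placed in the $i$th summand of $\Lambda^N$, and put $e_i^\alpha=e^{\alpha_{(i)}}$. On $\Lambda^N$ we use the cocycle
\begin{equation}\label{eq:cocycle}
\varepsilon\big((\alpha_i),(\beta_i)\big)=\varepsilon_0\Big(\sum\alpha_i,\sum\beta_i\Big)(-1)^{\sum_{i>j}\alpha_i\cdot\beta_j}.
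\end{equation}

\begin{Theorem}\label{thm:free}
There is an isomorphism of graded vertex superalgebras
$$\ev:\V(X)\otimes\KK\to V_{\Lambda^N}\otimes\KK,$$
compatible with embeddings. In particular, for $N=1$ and $\kk=\C$ we have $\V(X)\cong V_\Lambda$.
\end{Theorem}

\subsection{Trivializing the pigmented summands}
For a link diagram $L$, let $\lambda_i:\Psi(L)_i\to\KK\otimes\sO$ be $\theta_i^{\wri(L)}$ times the standard isomorphism to the empty web. For a general pigmentation $\pi$, give the components $j$ independent colours $w_j$. Let $\Phi_\pi$ be the splitting map for the partition by pigments, and put
$$\lambda_\pi=\prod_{\pi(j)<\pi(k)}(w_j-w_k)^{\lk(j,k)}\cdot(\lambda_1\otimes\dots\otimes\lambda_N)\circ\Phi_\pi .$$
For links in several spheres we take the tensor product of these maps.

\begin{Lemma}\label{lem:lambda}
\begin{enumerate}
\item The map $\lambda_\pi$ is an isomorphism $\Psi(L)_\pi\to\KK\otimes\sO$ with no colours inverted. It may therefore be specialized to any colouring.
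\item If $S$ is a pigmented lasagna diagram and $S^i$ is its part of pigment $i$, then $\lambda_\pi\circ\Psi(S)_\pi=\prod_i\theta_i^{-\chi(S^i)}\cdot\lambda_\pi$.
\item For any partition $L=L^1\cup L^2$,
$$\lambda_\pi\circ\Phi^{-1}=\prod_{j\subset L^1,\,k\subset L^2}\kappa_{jk}^{\lk(j,k)}\cdot\lambda_\pi\otimes\lambda_\pi,\qquad
\kappa_{jk}=\begin{cases}w_j-w_k&\pi(j)<\pi(k),\\ \theta_i^2&\pi(j)=\pi(k)=i,\\ w_k-w_j&\pi(j)>\pi(k).\end{cases}$$
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Where components $j,k$ of different pigments cross, $\Psi(L)_\pi$ has the resolution $U$. Changing such a crossing from positive to negative lowers $\lk(j,k)$ by one and acts by $\pm(w_j-w_k)^{-1}$. The linking numbers between layers are zero, so these factors cancel the product in the definition up to sign. The remaining maps are isomorphisms over $\KK\otimes\sO$.

(2) For constant $\pi$ this is \eqref{eq:mu}. The general case follows from the naturality of $\Phi_\pi$, because two components of $S$ have the same total linking number on the inner spheres as on the outer one.

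(3) The map $\phi$ is the identity on oriented resolutions, and the writhe of $L$ exceeds that of the layered diagram by $2\lk(L^1,L^2)$. This proves the formula for constant $\pi$. In general, compute both sides using the common subdivision of the two partitions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:free}}
We work over $\KK$. Given a pigmentation $\pi$ of the components of a skein, let $\Sigma^i$ be the part of pigment $i$, and put
$$\alpha_i=[\Sigma^i],\qquad\gamma_C=[C]_{(\pi(C))},\qquad c_\pi=\prod_i\theta_i^{-\chi(\Sigma^i)-\alpha_i^2}.$$
Extend $\lambda_\pi$ by zero to the other summands of $\Psi(\partial\Sigma)$, and define
\begin{equation}\label{eq:ev}
\ev(v\otimes\xi)=\sum_\pi c_\pi\Big\langle\xi,\ \lambda_\pi(v)\prod_CE^{\gamma_C}(w_C)\Big\rangle\qquad(v\in\Psi(\partial\Sigma),\ \xi\in\sD_\Sigma).
\end{equation}
This is invariant under isotopy. It is invariant under enlargement by Lemma \ref{lem:lambda}(2) and \eqref{eq:arcs}. The generator of $\Psi(\partial\Sigma)_\pi$ has degree $h=-2\sum_{i<j}\alpha_i\cdot\alpha_j$, so $\ev$ preserves weights.

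Consider two compatible pigmented skeins, with classes $(\alpha_i)$ and $(\beta_i)$. By Lemma \ref{lem:lambda}(3),
\begin{equation}\label{eq:theta}
\lambda_\pi\circ\Theta=(-1)^{\sum_{i>j}\alpha_i\cdot\beta_j}\prod_i\theta_i^{2\alpha_i\cdot\beta_i}\prod_{C,C'}(w_C-w_{C'})^{(\gamma_C,\gamma_{C'})}\cdot\lambda_\pi\otimes\lambda_\pi .
\end{equation}
The powers of $\theta_i$ cancel the cross terms in $c_\pi$. Since $h$ is even, comparison with \eqref{eq:lattice} and \eqref{eq:cocycle} shows that $\ev$ is a homomorphism.

To construct its inverse, we consider only skeins without closed components. This can always be arranged by adding small balls. Let $g_\pi$ be the generator of $\Psi(\partial\Sigma)_\pi$ with $c_\pi\lambda_\pi(g_\pi)=1$. Define a power series $G_{\Sigma,\pi}(w)$ with coefficients in $\V(X)$ by letting $\langle\xi,G_{\Sigma,\pi}\rangle$ be the class of $g_\pi\otimes\xi$. Then
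$$\ev\,G_{\Sigma,\pi}=\prod_CE^{\gamma_C}(w_C).$$
A pigmentation of $\partial\Sigma$ which does not extend over $\Sigma$ contributes zero to $\V(X)$, because dots slide along components. So the coefficients of the series $G_{\Sigma,\pi}$ span $\V(X)$. For the same reason, and by Lemma \ref{lem:lambda}(2), enlargement identifies $g_\pi$ with the corresponding generator for the new skein.

Any two homologous skeins are connected by isotopies, enlargements and their inverses. To see this, close them up with Seifert surfaces. The resulting surfaces are joined by a $3$-manifold embedded in $X\times[0,1]$, and each critical point of a generic height function changes the surface inside a ball. It follows that for constant pigment $i$, the element $G_{\Sigma,i}(0)$ depends only on $\gamma=[\Sigma]_{(i)}$. Call it $\mathsf e^\gamma$.

Now let $\Sigma$ be a union of parts $\Sigma_1,\dots,\Sigma_n$, each of constant pigment and possibly empty or disconnected. Let $\gamma_1,\dots,\gamma_n\in\Lambda^N$ be their classes. Every list of elements, each lying in one summand of $\Lambda^N$, arises in this way. Let $G(z)$ be the series obtained from $G_{\Sigma,\pi}$ by setting $w_C=z_a$ for $C\subset\Sigma_a$. Iterating \eqref{eq:theta} gives
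$$m(z_1,\dots,z_n)(\mathsf e^{\gamma_1}\otimes\dots\otimes\mathsf e^{\gamma_n})=\pm\prod_{a<b}(z_a-z_b)^{(\gamma_a,\gamma_b)}\cdot G(z),$$
with a sign determined by the $\gamma_a$. By Lemma \ref{lem:position}, $G(z)$ therefore depends only on the list of pairs $(\gamma_a,z_a)$. It is visibly independent of their order. Setting $z_a=z_b$ for two parts of equal pigment amounts to merging them, and an empty part may be omitted. These are exactly the relations \eqref{eq:arcs} in each summand of $\Lambda^N$. Hence $\prod_aE^{\gamma_a}(z_a)\mapsto G(z)$ defines a linear map $V_{\Lambda^N}\otimes\KK\to\V(X)$. It is surjective, and $\ev$ is a left inverse to it. So $\ev$ is an isomorphism. \qed

\subsection{Fields from surfaces}
We now regard $\Vb(X)$ as a subalgebra of $V_{\Lambda^N}\otimes\KK$. Let $\Sigma\subset X$ be a closed connected surface of genus $g$ and class $\alpha$, carrying a dot $a\in A$. By \eqref{eq:ev} it defines the element
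\begin{equation}\label{eq:surface}
[\Sigma,a]=\sum_ia(r_i)\,\theta_i^{2g-2-\alpha^2}\,e_i^\alpha\ \in\ \Vb(X).
\end{equation}

\begin{Corollary}\label{cor:spheres}
\begin{enumerate}
\item A sphere of square $-1$, taken with both orientations and all dots, generates a copy of $\sF$ in $\Vb(X)$.
\item Suppose that $X$ contains spheres whose intersection matrix is minus the Cartan matrix of a simply-laced simple Lie algebra $\g$. Taken with both orientations, they generate $L_N(\g)\otimes\kk$, where $L_N(\g)$ is the simple affine vertex algebra of level $N$.
\end{enumerate}
\end{Corollary}
\begin{proof}
(1) The elements are $\sum_ia(r_i)\theta_i^{-1}e_i^{\pm\alpha}$. By \eqref{eq:lattice}, the only singular products are between opposite orientations. They have a simple pole with residue $\pm\sum_ia(r_i)b(r_i)\theta_i^{-2}=\pm\tr(ab)$. The resulting map from $\sF$ is injective, since $\sF$ is free over $\kk$ and $\sF\otimes\KK$ is simple.

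(2) The spheres span the root lattice $Q$, and $V_Q=L_1(\g)$ by the Frenkel--Kac construction \cite{K}. The elements \eqref{eq:surface} are $\sum_ie_i^{\pm\alpha}$, with $\alpha$ a simple root. These are the Chevalley generators of the diagonal affine algebra in $L_1(\g)^{\otimes N}$. From the vacuum they generate an integrable highest weight module of level $N$, and such a module is irreducible.
\end{proof}

The product also produces an adjunction inequality. It should be compared with the vanishing theorem for lasagna modules in \cite{RWi}.

\begin{Corollary}\label{cor:adjunction}
In the universal case, either the discriminant of $P$ acts invertibly on $\Vb(X)$, or every closed connected surface in $X$ satisfies $2g\ge\alpha^2$.
\end{Corollary}
\begin{proof}
Take $a=\prod_{j\ne i}(x-r_j)$ in \eqref{eq:surface}. This shows that $\Vb(X)\otimes_\kk\C[r_1,\dots,r_N]$ contains $\theta_i^{2g-\alpha^2}e_i^{\pm\alpha}$. The leading coefficient of their product is $\pm P'(r_i)^{2g-\alpha^2}\mathbf 1$. The product of these elements over $i$ is, up to sign, the discriminant raised to the power $2g-\alpha^2$. It lies in $\Vb(X)$ because $\kk$ is a direct summand of $\C[r_1,\dots,r_N]$.
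\end{proof}

\section{Blow-ups and smooth structures}\label{sec:smooth}

Call $(\kk,P)$ \emph{admissible} if $\kk$ is a polynomial ring over $\C$, the discriminant of $P$ is nonzero, and the locus where $P$ has a triple root has codimension at least two. The universal case is admissible. So is $\kk=\C[t]$ with $P=x^N-x-t$, for $N\ge2$.

\subsection{Knot traces}
Let $X_K$ be obtained from the $4$-ball by attaching a $2$-handle along the knot $K$ with framing $-1$, and let $\alpha$ generate $H_2(X_K;\Z)$.

\begin{Proposition}\label{prop:low}
Let $(\kk,P)$ be admissible. Suppose that $K$ has a diagram with $c\ge0$ crossings, all positive, and $s$ Seifert circles. Then the weight $0$ part of $\Vb(X_K)$ is $\kk\mathbf 1$. The weight $\frac12$ part is $A\oplus A$, spanned by the elements
$$\sum_ia(r_i)\,\theta_i^{c-s}\,e_i^{\pm\alpha},\qquad a\in A.$$
\end{Proposition}
\begin{proof}
By Theorem \ref{thm:free}, weight $0$ occurs only in class $0$ and weight $\frac12$ only in the classes $\pm\alpha$. In both cases $h=0$. Reversing $K$ if necessary, it suffices to treat the classes $0$ and $\alpha$.

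As in \cite{MN}, make a filling transverse to the cocore of the handle, push everything else into the $0$-handle, and enlarge. We obtain a skein with one ball, whose surface consists of parallel cores and whose link $L$ consists of parallel copies of $K$ with framing $-1$.

Localize $\kk$ at a closed point where $P$ has no triple root. Apply Proposition \ref{prop:cable} to the fibre of $C(L)$. By Nakayama's lemma, $C(L)$ has no homology in positive degrees, and $H^0(C(L))$ is spanned by the images of annulus maps whenever $L$ has at least two components. Filter $F(\Sigma)$ by the order of distributions. The subquotient of order $k$ has homology only in degrees at most $-2k$. So every label of degree $0$ comes from $H^0(C(L))$.

Suppose that a label comes from the annulus map of an arc $\sigma$. The annulus and the two cores attached to it form a dotted sphere. This sphere bounds the $3$-ball $\sigma\times D^2$ in the handle, which misses the rest of the filling, so it can be replaced by a scalar. By induction we reduce to $L=\emptyset$ in class $0$, and to $L=K$ in class $\alpha$.

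Since the diagram is positive, $H^0(C(K))$ is a quotient of the state space $A^{\otimes s}$ of the oriented resolution. All dots act in the same way on homology, so $1^{\otimes s}$ generates it over $A$. We have $\lambda_i(1^{\otimes s})=\theta_i^{c-s}$, and $c_\pi=1$ for a single core. This gives the displayed elements.

So $\Vb(X_K)$ contains the free modules in the statement, and agrees with them in these weights away from a subset of codimension two. A rational function on affine space which is regular away from such a subset is a polynomial. The result follows.
\end{proof}

\subsection{The blow-up formula}

\begin{Theorem}\label{thm:blowup}
If $(\kk,P)$ is admissible then $\Vb(\CPb)\cong\sF$. If moreover $\kk=\C[t]$, then
$$\Vb(X_1\#X_2)\cong\Vb(X_1)\otimes_\kk\Vb(X_2)$$
for all four-manifolds $X_1,X_2$. In particular $\Vb(X\#\CPb)\cong\Vb(X)\otimes_\kk\sF$.
\end{Theorem}
\begin{proof}
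Removing a ball does not change $\Vb$, since it does not change $\Lambda$ and every filling can be moved off the ball. So we may replace $\CPb$ by the trace of the unknot. By Corollary \ref{cor:spheres}, $\Vb(\CPb)=\sF\otimes M$, where $M$ is the space killed by the annihilation operators. The boson--fermion correspondence gives $V_{\Z^N}\otimes\KK=\sF\otimes\KK$, so $M$ consists of multiples of the vacuum. By Proposition \ref{prop:low}, $M=\kk\mathbf 1$.

Now let $\kk=\C[t]$. A tensor product of torsion-free modules is then torsion-free. So Theorem \ref{thm:free} identifies $\Vb(X_1)\otimes\Vb(X_2)$ with the subalgebra of $\Vb(X_1\#X_2)$ generated by the two factors. To see that this is everything, we cut the neck as in \cite{MN}.

Isotope a filling so that its balls miss the neck $S^3\times[-1,1]$ and its surface meets the neck in $L\times[-1,1]$, where $L$ lies inside a $3$-ball $D$. Enlarge by the $4$-ball $D\times[-1,1]$. The link on its boundary is a split union of $L$ and its mirror image. So the new skein is also an enlargement of a skein $\Sigma_1\sqcup\Sigma_2$ with $\Sigma_j\subset X_j$, and that enlargement is an equivalence of complexes. Thus the filling is equivalent to one with label in $H(F(\Sigma_1)\otimes_\kk F(\Sigma_2))$.

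Both factors are complexes of free $\kk$-modules. By the K\"unneth theorem, this homology is the direct sum of $H(F(\Sigma_1))\otimes H(F(\Sigma_2))$ and a torsion module. Finally, $\Theta$ is the identity for this pair of skeins, so a label $a\otimes b$ represents $\pm a_{(-1)}b$.
\end{proof}

\subsection{An exotic pair}
Let $K_1$ be the positive form of the knot $5_2$, and let $K_2$ be the pretzel knot $P(3,-3,-8)$, which is slice. The traces $X_{K_1}$ and $X_{K_2}$ are homeomorphic (\cite{A}; see \cite[Section 1]{RWi}).

\begin{Theorem}\label{thm:exotic}
Let $N\ge2$, and let $(\kk,P)$ be admissible with nonconstant discriminant. Then $\Vb(X_{K_2})\cong\sF$, whereas $\Vb(X_{K_1})$ is not isomorphic to $\sF$ as a weight-graded vertex superalgebra over $\kk$. Hence neither $\V$ nor $\Vb$ is a homeomorphism invariant.
\end{Theorem}
\begin{proof}
Since $K_2$ is slice, $X_{K_2}$ contains a sphere of square $-1$ and embeds in $\CPb$. The embedding is an isomorphism on $H_2$. So $\sF\subset\Vb(X_{K_2})\subset\Vb(\CPb)=\sF$.

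On the weight $\frac12$ part of $\sF$, the product $a_{(0)}b$ is a perfect pairing with values in $\kk\mathbf 1$. The standard diagram of $K_1$ has $c=5$ and $s=4$. By Proposition \ref{prop:low}, the weight $\frac12$ part of $\Vb(X_{K_1})$ is $A\oplus A$. Each summand is isotropic, and they are paired by
$$\pm\sum_ia(r_i)b(r_i)\theta_i^2=\pm\tr\big(ab\,(P')^2\big).$$
The determinant of this form is the square of the discriminant up to sign, which is not a unit.
\end{proof}

\appendix

\section{The top degree of a cable}

Here we prove the estimate used in Proposition \ref{prop:low}. For $N=2$, degree bounds of this kind appear in \cite{T} and are applied to lasagna modules in \cite[Section 5]{RWi}. We include an argument because we also need a description of the generators, and we need it for all $N$.

Let $K$ have a diagram with $c\ge0$ crossings, all positive. Let $L$ consist of $n$ parallel copies of $K$ with framing $-1$, oriented so that their algebraic number is $\nu$. The framing identifies a neighbourhood of $K$ with $D^2\times S^1$. Let $\sigma\subset D^2$ be an arc which joins two oppositely oriented strands and misses the others, and let $L'$ be $L$ without these two strands. The annulus $\sigma\times S^1$, with a disc removed, is a cobordism to $L$ from the split union of $L'$ and an unknot. We call the induced map an \emph{annulus map}.

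\begin{Proposition}\label{prop:cable}
Let $\kk=\C$, suppose that $P$ has no triple root, and let $\nu\in\{0,1\}$. Then $H^h(C(L))=0$ for $h>0$. If $n\ge2$, then $H^0(C(L))$ is spanned by the images of the annulus maps.
\end{Proposition}

By Lemma \ref{lem:rigid}, any two conventions for cobordism maps agree up to nonzero scalars. So the statement does not depend on the convention.

\subsection{Full twists}
Let $P=x^2$. By \cite{BHPW} we may identify $C(T)$ with a complex of crossingless tangles as in \cite{BN}. We use the grading $\tilde h=h+\frac12\wri$, in which the two resolutions of any crossing have degrees $\pm\frac12$. This grading is independent of orientations and is preserved by Reidemeister moves II and III. A negative curl lowers it by $\frac12$.

The \emph{through-degree} of a crossingless tangle is the number of arcs joining its bottom to its top. Let $\tau_n$ be the blackboard $n$-cable of a negative curl.

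\begin{Lemma}\label{lem:twist}
For $l\ge1$, the complex of $\tau_n^l$ is homotopy equivalent to one in which every term of through-degree $k$ has $\tilde h\le-lk^2/2$.
\end{Lemma}
\begin{proof}
Composition does not increase through-degree, so we may take $l=1$. We use induction on $n$, the case $n=0$ being trivial. Let $J_n$ be the negative braid in which one strand circles $n$ others. Then $\tau_{n+1}$ is obtained by placing a negative curl beside $\tau_n$ and composing with $J_n$.

Take a term of through-degree $k$ in the complex of $\tau_n$. Its caps slide through $J_n$ by Reidemeister moves II, leaving $J_k$, which has $2k$ crossings. The identity resolution of $J_k$ has degree $-k$. It contributes a term of through-degree $k+1$, in degree at most
$$-\tfrac12k^2-\tfrac12-k=-\tfrac12(k+1)^2.$$
Every other resolution contributes through-degree at most $k-1$, in degree at most
$$-\tfrac12k^2-\tfrac12+k=-\tfrac12(k-1)^2.$$
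Replacing the subquotients of a finite, termwise split filtration by equivalent complexes gives an equivalent complex with the new terms. The lemma follows.
\end{proof}

\subsection{The case of a double root}
We keep $P=x^2$ and for the moment allow any orientations. Let $\bar n\in\{0,1\}$ be the parity of $n$. The link $L$ is the blackboard cable of the diagram with $\tau=\tau_n^{c+1}$ inserted, and its writhe is $-\nu^2$. Replace $\tau$ by the complex $Q$ of Lemma \ref{lem:twist}, and filter by the degree in $Q$.

Insert into the cable a term $W$ of $Q$ with through-degree $k$. Sliding its cups around the knot leaves a diagram with $ck^2$ crossings. So $W$ contributes only in degrees
$$\tilde h\le\tfrac12ck^2-\tfrac12(c+1)k^2=-\tfrac12k^2 .$$
Since $k\equiv n$ modulo $2$, all homology of $L$ satisfies
\begin{equation}\label{eq:bound}
\tilde h\le-\bar n/2 .
\end{equation}
Equality requires that $W$ have through-degree $\bar n$ and lie in degree $-(c+1)\bar n/2$. No term of $Q$ has larger degree, so each such $W$ is a subcomplex of $Q$. The homology in degree $\tilde h=-\bar n/2$ is spanned by the images of the inclusions $W\to Q\simeq\tau$.

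Now let $\nu=\bar n$, so that this degree is $h=0$. After an isotopy, the orientations of the strands alternate. If $n\ge2$, then $W=W'\circ b^*$, where $b^*$ is a cap on two adjacent strands. Let $b$ be the corresponding cup. By adjunction, every map $W'\circ b^*\to\tau$ factors through the saddle $\tau\circ b\circ b^*\to\tau$. In the cable, this saddle is an annulus map. This proves Proposition \ref{prop:cable} for $P=x^2$.

\subsection{The general case}
We use the decomposition theorem of Rose and Wedrich \cite{RWe}, in the functorial form \cite[Theorem C]{MWW2}. Suppose that $P$ has roots of multiplicities $N_1,N_2,\dots$, and grade the homology of a framed link by $h+\wri$. The theorem states that the homology of $L$ is the direct sum, over all assignments of its components to the roots, of the tensor product of the undeformed $\gl_{N_i}$ homologies of the resulting sublinks $L^i$. Under this isomorphism, cobordism maps become the corresponding tensor products of cobordism maps, up to nonzero scalars.

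In our case each $N_i$ is $1$ or $2$. Each $L^i$ is again a cable, with algebraic number $\nu_i$ and writhe $-\nu_i^2$, and $\sum\nu_i=\nu$. If $N_i=1$, its homology is one-dimensional in degree $h+\wri=-\nu_i^2$, and the annulus maps are isomorphisms. If $N_i=2$, then \eqref{eq:bound} gives $h+\wri\le-(\nu_i^2+\bar\nu_i)/2$, where $\bar\nu_i$ is the parity of $\nu_i$. In both cases $h+\wri\le-|\nu_i|$. So the homology of $L$ satisfies
$$h-\nu=h+\wri\le-\sum_i|\nu_i|\le-\nu ,$$
which is the first claim.

A summand can reach $h=0$ only if every $\nu_i$ is $0$ or $1$, and then only through the top degree of each factor. If $n\ge2$, some $L^i$ in such a summand has at least two components. Its top homology is spanned by the images of annulus maps, by the cases already treated. Their arcs can be chosen to miss the strands of the other sublinks, so they define annulus maps for $L$. The images of these maps span the summand in degree $h=0$. \qed

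\end{document}
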